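\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Diff}{\operatorname{Diff}_c}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\title[Approximating homeomorphisms in high dimensions]{Approximating Sobolev homeomorphisms by diffeomorphisms in high dimensions}
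\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $n\geq 4$ and $1\leq p<[n/2]$, a $W^{1,p}$ homeomorphism of a Lipschitz domain in $\R^n$ is a strong limit of diffeomorphisms if and only if its Jacobian does not change sign. In odd dimensions this holds for $p=[n/2]$ too. We show that the exponent is sharp for $n\geq 12$: there is a piecewise affine homeomorphism of a smooth domain that is not even a weak limit of diffeomorphisms in $W^{1,p}$ for any $p>[n/2]$. We also give a bi-Lipschitz counterexample to the Ball--Evans problem for all $n\geq5$ and $p>n-1$.
\end{abstract}

\maketitle

\section{Introduction}

The main results of this paper are Theorem~\ref{TA} and Theorem~\ref{TB}; Theorem~\ref{TC} complements them in lower dimensions. We always assume that $n\geq 4$, and $[t]$ stands for the integer part of $t$.

The Ball--Evans problem \cite{Ball} asks whether a homeomorphism $f\in W^{1,p}(\Omega,\R^n)$ is a strong limit of diffeomorphisms, or of piecewise affine homeomorphisms. The answer is positive in the plane \cite{IKO,HP} and, according to two recent preprints \cite{OAI}, in dimension three. In higher dimensions Campbell, Hencl and Tengvall \cite{CHT}, following Hencl and Vejnar \cite{HV}, found an obstruction.

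\begin{theorem}[Campbell--Hencl--Tengvall]
\label{TCHT}
If $1\leq p<[n/2]$, then there is a homeomorphism $f\in W^{1,p}((-1,1)^n,\R^n)$ such that both sets $\{J_f>0\}$ and $\{J_f<0\}$ have positive measure. It is not a strong limit of diffeomorphisms.
\end{theorem}

For $p>[n/2]$ the Jacobian cannot change sign, by a theorem of Hencl and Mal\'y \cite{HM}. This leaves two questions. {\em Is the sign of the Jacobian the only obstruction when $p$ is small? Is there any obstruction when $p$ is large?} The second one is Open problem~3 in Hencl's survey \cite{Hencl}. We answer both questions in the affirmative.

Goldstein, Grochulska and Haj\l{}asz \cite[Theorem~1.2]{GGH} proved that a measurable matrix field agrees on a large set with the derivative of a diffeomorphism, provided it has positive determinant and satisfies a necessary volume inequality. Their theorem gives no estimate on the exceptional set. Our first result shows that conditions of the same two kinds are all that is needed for approximation in the Sobolev norm, as long as
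\begin{equation}
\label{range}
1\leq p<[n/2],\qquad\text{or}\qquad p=[n/2]\ \text{ and $n$ is odd.}
\end{equation}

\begin{theorem}
\label{TA}
Assume \eqref{range}. Let $\Omega\subset\R^n$ be a bounded Lipschitz domain and let $f\in W^{1,p}(\Omega,\R^n)$. The following conditions are equivalent:
\begin{enumerate}[(a)]
\item $f$ is a strong $W^{1,p}(\Omega)$ limit of orientation preserving diffeomorphisms $\Omega\to\R^n$;
\item $J_f\geq0$ a.e., and $f$ is one-to-one on $\{J_f>0\}\setminus Z$ for some set $Z$ of measure zero;
\item $f$ is a strong $W^{1,p}(\Omega)$ limit of $C^\infty$-diffeomorphisms of $\R^n$, each equal to the identity outside a compact set.
\end{enumerate}
If in addition $\Omega$ is a cube, $f(\Omega)\subset\overline\Omega$ and $f-\id\in W^{1,p}_0(\Omega,\R^n)$, then the diffeomorphisms in (c) can be chosen equal to the identity outside a compact subset of $\Omega$.
\end{theorem}

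Condition (b) is a form of the Ciarlet--Ne\v{c}as condition \cite{CN}. The map $f$ need not be continuous and its Jacobian may vanish. If $J_f>0$ a.e., we can also make a $C^1$ approximating diffeomorphism coincide with $f$ outside a set of small measure (Remark~\ref{RLusin}). For homeomorphisms, after a reflection if necessary, we obtain the following.

\begin{corollary}
\label{CA}
Assume \eqref{range}. A $W^{1,p}$ homeomorphism of a bounded Lipschitz domain is a strong limit of diffeomorphisms if and only if $J_f\geq0$ a.e.\ or $J_f\leq0$ a.e.
\end{corollary}

By exhaustion, the same is true on every domain with $W^{1,p}_\loc$ in place of $W^{1,p}$. Thus the Ball--Evans problem has a complete answer in the whole range of Theorem~\ref{TCHT}.

The proof of Theorem~\ref{TA} combines general position for a low-dimensional skeleton with two tools from the theory of Sobolev maps into manifolds: projection from a generic point \cite{HKL} and homogeneous extension from a generic grid \cite{White,Bethuel}. The point is that both can be used without leaving the closure of diffeomorphisms.

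Above the exponent $[n/2]$ the situation is entirely different, even for the most regular non-smooth homeomorphisms.

\begin{theorem}
\label{TB}
Let $n\geq12$. There is a bounded smooth domain $\Omega\subset\R^n$ and a piecewise affine homeomorphism $f$, defined in a neighborhood of $\overline\Omega$ and with positive Jacobian, which has the following property. If $p>[n/2]$, then no sequence of diffeomorphisms $g_j:\Omega\to\R^n$ that is bounded in $W^{1,p}_\loc$ converges to $f$ in $L^1_\loc$.
\end{theorem}

Note that $f$ is bi-Lipschitz on $\overline\Omega$, and that nothing is required of the images $g_j(\Omega)$. The theorem also gives a negative answer, for $n\geq 12$, to Open problem~2 of \cite{Hencl} on smoothing of piecewise affine homeomorphisms. In dimensions three and four the answer is positive \cite{CDV}. Together, Theorems~\ref{TA} and~\ref{TB} identify the critical exponent.

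\begin{corollary}
Let $n\geq 12$ and $1\leq p<\infty$; if $n$ is even, assume that $p\neq n/2$. Every $W^{1,p}$ homeomorphism of every bounded Lipschitz domain in $\R^n$ with $J_f\geq0$ a.e.\ is a strong limit of diffeomorphisms if and only if $p\leq[n/2]$.
\end{corollary}

That exotic spheres obstruct smoothing of homeomorphisms goes back to Munkres \cite{Munkres}; see \cite{Gong} for a use in Sobolev extension problems. The difficulty in Theorem~\ref{TB} is that for $p$ close to $n/2$, Sobolev convergence gives uniform convergence only on generic submanifolds of half the dimension. What survives is the linking numbers of such submanifolds, as in \cite{HM}. We therefore build a domain in which finitely many of these linking numbers already rule out every diffeomorphism. Linking numbers have been used in a similar spirit to prove that certain polyhedra do not embed \cite{FKT,SSS}.

For $p>n-1$ the convergence is locally uniform, and classical obstructions can be used directly. This yields counterexamples from dimension five on, and for both versions of the problem.

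\begin{theorem}
\label{TC}
Let $n\geq5$. There is a bounded smooth domain $\Omega\subset\R^n$ and a bi-Lipschitz map $f:\overline\Omega\to\R^n$ with the following property. If $p>n-1$, then no sequence of diffeomorphisms, or of piecewise affine homeomorphisms, $g_j:\Omega\to\R^n$ that is bounded in $W^{1,p}_\loc$ converges to $f$ in $L^1_\loc$.
\end{theorem}

The topology behind Theorem~\ref{TC} is not new. The example is a relative of Lashof's non-smoothable knot \cite{Lashof}, made bi-Lipschitz by Sullivan's theorem \cite{Sullivan}.

Let us state what is not proved here. The domains in Theorems~\ref{TB} and~\ref{TC} are not contractible, and our method needs this; we do not decide the problem on a ball for $p>[n/2]$. Nor do we treat $p=n/2$ for even $n$, the exponents $p\geq2$ for $n=4$, or $[n/2]<p\leq n-1$ for $5\leq n\leq11$.

Section~\ref{S2} fixes the notation. Section~\ref{S3} contains the constructions needed for Theorem~\ref{TA}, which is proved in Section~\ref{S4}. In Section~\ref{S5} we quote the topological results that we use and prove two short lemmata. Sections~\ref{S6} and~\ref{S7} contain the proofs of Theorems~\ref{TB} and~\ref{TC}.

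\section{General notation}
\label{S2}

A homeomorphism or a diffeomorphism $\Omega\to\R^n$ is always understood to be onto its image. Diffeomorphisms are of class $C^1$, and {\em smooth} means $C^\infty$. Piecewise affine maps are affine on the simplices of a locally finite triangulation. We write $J_f=\det Df$, and $|E|$ is the Lebesgue measure of $E$. The letter $C$ denotes constants that depend on $n$ and $p$ only.

For an open set $U\subset\R^n$, $\Diff(U)$ is the group of smooth diffeomorphisms of $\R^n$ that equal the identity outside a compact subset of $U$.

Let $Q$ be an open cube. A {\em self-map of $Q$} is a $C^1$ map $F:\R^n\to\R^n$ such that $F(Q)\subset Q$ and $F=\id$ outside a compact subset of $Q$. A compact set $K\subset Q$ is a {\em regular cell} of $F$ if $F$ is an orientation preserving diffeomorphism in a neighborhood of $K$ and $F(K)$ is a closed ball.

A {\em grid of size $s$} is the decomposition of $\R^n$ into closed cubes with vertices in $v+s\Z^n$, for some $v\in\R^n$. Its faces $\sigma$ are closed, $\mathring\sigma$ and $\partial\sigma$ are the relative interior and boundary, and $D_\sigma$ is the derivative along $\sigma$. For a vertex, $\mathring\sigma=\sigma$ and $W^{1,p}(\sigma,\R^n)=\R^n$.

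We identify $\Sph^n$ with $\R^n\cup\{\infty\}$. Homology and cohomology have integer coefficients unless stated otherwise, and $\lk$ is the linking number.

\section{Preliminaries for Theorem~\ref{TA}}
\label{S3}

In this section and the next one we assume \eqref{range} and set $m=[p]$. Thus
\begin{equation}
\label{dims}
2m+2\leq n,\qquad\text{or}\qquad 2m+1=n\ \text{ and }\ p=m\geq2.
\end{equation}

\subsection{Maps that are diffeomorphic on a large set}

\begin{lemma}
\label{Lcells}
Let $f$ satisfy condition (b) of Theorem~\ref{TA} and let $\eps>0$. There is an open cube $Q\supset\Omega$, a smooth self-map $F$ of $Q$, and regular cells $K_1,\dots,K_N\subset\Omega$ of $F$ with pairwise disjoint images, such that
$$
\|F-f\|_{W^{1,p}(\Omega)}<\eps
\qquad\text{and}\qquad
\Big|\Omega\setminus\bigcup\nolimits_iK_i\Big|<\eps .
$$
Under the additional assumptions of Theorem~\ref{TA} we can take $Q=\Omega$.
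\end{lemma}

\begin{proof}
\step{Step 1. Lusin approximation.}
Let $\delta>0$. Extending $f$ to $\R^n$ and using \cite[Section~6.6.3]{EG}, we find $F_0\in C^1(\R^n,\R^n)$ with
\begin{equation}
\label{lusin}
\|F_0-f\|_{W^{1,p}(\Omega)}<\delta,\qquad |\{x\in\Omega:F_0(x)\neq f(x)\}|<\delta .
\end{equation}
Take a cube $Q\supset\overline\Omega\cup F_0(\overline\Omega)$ and a cut-off function $\chi$ equal to $1$ on $\overline\Omega$ and supported in $Q\cap F_0^{-1}(Q)$. Then $F_1=\chi F_0+(1-\chi)\id$ is a self-map of $Q$ that satisfies \eqref{lusin}.

Under the additional assumptions, let $Q=\Omega$ be centered at $0$ and extend $f$ by the identity. The maps $\lambda f(\cdot/\lambda)$, $\lambda<1$, satisfy (b) and converge to $f$ as $\lambda\to1$. So we may assume that $f=\id$ outside $\lambda Q$ and $f(\lambda Q)\subset\lambda\overline Q$. Fix $\mu\in(\lambda,1)$, a cut-off function $\chi$ supported in $\mu Q$ with $\chi=1$ on $\lambda Q$, and a smooth Lipschitz map $\rho:\R^n\to Q$ with $\rho=\id$ on $\mu Q$. The self-map $F_1=\chi\,(\rho\circ F_0)+(1-\chi)\id$ equals $f$ wherever $F_0$ does, and it tends to $f$ in $W^{1,p}$ when $F_0$ does. Hence we may again assume that $F_1$ satisfies \eqref{lusin}.

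Since $DF_1=Df$ a.e.\ on $\{F_1=f\}$, there are disjoint compact sets $E_+,E_0\subset\Omega$ with $|\Omega\setminus(E_+\cup E_0)|<\delta$, such that $F_1$ is one-to-one with positive Jacobian on $E_+$, and $J_{F_1}=0$ on $E_0$.

\step{Step 2. The degenerate part.}
Choose $\theta<1$ with $(1-\theta^n)|\Omega|<\delta$, and a cut-off function $\eta\in C_c^\infty(B(0,1))$ equal to $1$ on $B(0,\theta)$. By Vitali's theorem, finitely many disjoint balls $\overline B(x_i,r_i)\subset\Omega\setminus E_+$, with $x_i\in E_0$ and arbitrarily small radii, cover $E_0$ up to measure $\delta$. For affine maps $A_i$ let
$$
F_2(x)=F_1(x)+\sum\nolimits_i\eta\Big(\frac{x-x_i}{r_i}\Big)\big(A_i(x)-F_1(x)\big).
$$
If the radii are small and each $A_i$ is close enough to the first order Taylor polynomial of $F_1$ at $x_i$, then $F_2$ is a self-map of $Q$ and $\|F_2-F_1\|_{C^1}<\delta$.

The matrices $DF_1(x_i)$ are singular, so we can choose the $A_i$ of rank exactly $n-1$, with pairwise distinct image hyperplanes $\Pi_i$. The sets $A_i^{-1}(\Pi_j)$, $j\neq i$, and $E_+\cap F_1^{-1}(\Pi_j)$ have measure zero. Choose compact sets $E_+'\subset E_+$ and $E_i\subset B(x_i,\theta r_i)$ that avoid them, so that $E=E_+'\cup\bigcup_iE_i$ satisfies $|\Omega\setminus E|<4\delta$. The compact sets $F_2(E_+')$ and $F_2(E_i)$ are pairwise disjoint. They remain so when the $A_i$ are slightly perturbed to have positive determinant. After this perturbation $F_2$ is one-to-one with positive Jacobian on $E$, so it is a diffeomorphism near $E$.

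\step{Step 3. The cells.}
Let $F$ be a mollification of $F_2$ with an even kernel, so close to $F_2$ in $C^1$ that $\|F-F_2\|_{C^1}<\delta$ and $F$ is a self-map of $Q$ and an orientation preserving diffeomorphism on an open set $U$, where $E\subset U\Subset\Omega$. By Vitali's theorem there are finitely many disjoint closed balls in $F(U)$ whose preimages $K_i$ under $F|_U$ cover $U$ up to measure $\delta$. Then $|\Omega\setminus\bigcup_iK_i|<5\delta$, and it remains to take $\delta$ small.
\end{proof}

The cells will be put in place by the disc theorem of Palais and Cerf \cite{Palais}, \cite[Section~8.3]{Hirsch}.

\begin{lemma}
\label{Ldisc}
Let $\alpha_1,\dots,\alpha_N$ and $\beta_1,\dots,\beta_N$ be orientation preserving smooth embeddings of a closed $n$-ball into an open cube $Q$, with pairwise disjoint images within each of the two families. Then there is $G\in\Diff(Q)$ with $G\circ\alpha_i=\beta_i$ for all $i$.
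\end{lemma}

\subsection{Moving a skeleton}

The next lemma says that on an $m$-dimensional skeleton a diffeomorphism can imitate any map. It is the only place where we use the full strength of \eqref{dims}.

\begin{lemma}
\label{Lskel}
Let $M\subset\R^n$ be an $m$-connected open set. Let $Y_0\subset Y$ be finite unions of faces of a grid, of dimension at most $m$. Let $G_0$ be a smooth diffeomorphism of $\R^n$ and let $u:Y\to\R^n$ be Lipschitz. Assume that $u=G_0$ on $Y_0$, and that $u(\sigma)\cup G_0(\sigma)\subset M$ for every face $\sigma\subset Y$ not contained in $Y_0$. Then there are $\Phi_\nu\in\Diff(M)$ such that $G_\nu=\Phi_\nu\circ G_0$ equals $u$ on $Y_0$ and $G_\nu\to u$ in $W^{1,p}(\sigma)$ for every face $\sigma\subset Y$.
\end{lemma}

\begin{proof}
We add faces to $Y_0$ one at a time, in the order of non-decreasing dimension. Suppose that $G_\nu$ have been found for $Y'\supset Y_0$, and let $\sigma$ be the next face. Thus $\partial\sigma\subset Y'$ and $j=\dim\sigma\leq m$.

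\step{Step 1. Matching the boundary values.}
The faces of $\partial\sigma$ have dimension less than $p$, so $w_\nu=G_\nu-u\to0$ uniformly on $\partial\sigma$. Extend $w_\nu$ to $\sigma$ as a function homogeneous of degree one about the center. The extensions are Lipschitz and tend to zero uniformly and in $W^{1,p}(\sigma)$. The Lipschitz map $u+w_\nu-G_\nu$ vanishes on $\partial\sigma$, so it is a limit of maps in $C_c^\infty(\mathring\sigma,\R^n)$, uniformly and in $W^{1,p}$. For large $\nu$ we thus obtain smooth maps $e_\nu:\sigma\to M$ with $e_\nu=G_\nu$ near $\partial\sigma$ and $e_\nu\to u$ in $W^{1,p}(\sigma)$. If $j=0$, we take $e_\nu=u$.

Fix $\nu$ and write $G=G_\nu$, $e=e_\nu$, $M'=M\setminus G(Y')$. Let $\mathscr A$ be the closure in $W^{1,p}(\sigma)$ of $\{\Phi\circ G|_\sigma:\Phi\in\Diff(M')\}$. Since such $\Phi$ do not change $G$ on $Y'$, it suffices to prove that $e\in\mathscr A$.

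Call a smooth embedding $h:\sigma\to M$ {\em admissible} if $h=G$ near $\partial\sigma$ and $h(\mathring\sigma)\subset M'$. Call two admissible maps {\em equivalent} if they are joined by a smooth path of admissible maps, all equal to $G$ in one neighborhood of $\partial\sigma$. By the isotopy extension theorem \cite[Section~8.1]{Hirsch}, equivalent maps differ by an element of $\Diff(M')$. The set $\mathscr A$ is invariant under this group, so if one of two equivalent maps is in $\mathscr A$, then so is the other.

\step{Step 2. General position.}
Since $M$ is $m$-connected, there is a smooth homotopy $h_t:\sigma\to M$ with $h_1=e$ and $h_t(x)=G(x)$ for $t$ near $0$ and for $x$ near $\partial\sigma$. Let $\chi(x,t)\geq0$ be a smooth function that vanishes for $t$ near $0$ and for $x$ near $\partial\sigma$, and is positive on the closure of $\{h_t(x)\neq G(x)\}$. Replace $h_t(x)$ by $h_t(x)+\chi(x,t)q(x)$, where $q$ is a small polynomial map of degree at most three. The map $h_t$ is admissible unless one of the following systems of $n$ equations has a solution:
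\begin{enumerate}[(i)]
\item $D_\sigma h_t(x)\xi=0$, where $|\xi|=1$;
\item $h_t(x)=h_t(y)$, where $x\neq y$ are in $\mathring\sigma$;
\item $h_t(x)=G(y)$, where $x\in\mathring\sigma$ and $y\in\mathring\tau$ for a face $\tau\subset Y'$.
\end{enumerate}
Counting $t$, the numbers of unknowns are $2j$, $2j+1$ and $j+\dim\tau+1$. As $G$ is a diffeomorphism, at a solution $\chi$ is positive at $(x,t)$ or, in case (ii), at $(y,t)$. Hence the derivative of the system with respect to $q$ is onto. By Sard's theorem, for almost every $q$ the derivative with respect to the unknowns is onto at every solution.

If $2m+2\leq n$, or if $j<m$, there are fewer unknowns than equations and therefore no solutions. Then $h_1$ is equivalent to $G|_\sigma$, so $h_1\in\mathscr A$. Letting $q\to0$ we get $e\in\mathscr A$.

\step{Step 3. The case $n=2m+1$ and $j=p=m\geq2$.}
Now (i) has no solutions, and neither has (iii) when $\dim\tau<m$. The remaining solutions are non-degenerate. They cannot accumulate at the diagonal, since the $h_t$ are immersions, nor at the boundaries of the faces. So there are finitely many of them; we call them {\em crossings}. The same count shows that for almost every $q$ no crossing occurs at $t=1$ and no two occur at the same time. It suffices to show that the property $h_t\in\mathscr A$ persists when $t$ passes a crossing time $t_0$.

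Let $h=h_{t_0}$. Two $m$-dimensional sheets pass through the crossing point: a piece $S_1$ of $h(\sigma)$, and a piece $S_2$ of $h(\sigma)$ or of $G(\tau)$. Non-degeneracy means that their tangent planes span a hyperplane and that their relative velocity is transversal to it. Choose coordinates $(\xi,\zeta,z)\in(-1,1)^m\times(-1,1)^m\times(-1,1)$ on a neighborhood of this point in $M$, in which $h(\sigma)\cup G(Y')$ consists of
$$
S_1=\{(\xi,0,0)\}\qquad\text{and}\qquad S_2=\{(0,\zeta,0)\}.
$$
For $\phi\in C_c^\infty((-1,1)^m)$ with $|\phi|<1$, let $h^\phi$ be obtained from $h$ by lifting $S_1$ to the graph $\{(\xi,0,\phi(\xi))\}$. It is admissible if and only if $\phi(0)\neq0$. By convexity, $h^\phi$ and $h^{\phi'}$ are equivalent when $\phi(0)\phi'(0)>0$.

Since $m\geq2$, there are $\psi_l\in C_c^\infty((-1,1)^m)$ with $0\leq\psi_l\leq1$, $\psi_l(0)=1$ and $\psi_l\to0$ in $W^{1,m}$. The functions $(1-\psi_l)\phi+\psi_l\phi'$ take the value $\phi'(0)$ at the origin and converge to $\phi$ in $W^{1,m}$. Therefore, if one admissible map $h^{\phi'}$ is in $\mathscr A$, then all $h^\phi$ are.

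It remains to see that $h_t$ is equivalent to some $h^\phi$ for $t\neq t_0$ close to $t_0$. If $h'$ is $C^1$-close to $h$ and equals $G$ near $\partial\sigma$, the projections of the two sheets to the $(\xi,\zeta)$-plane meet at exactly one point near the origin. Let $\ell(h')$ be the difference of their heights over that point. Then $h'$ is admissible if and only if $\ell(h')\neq0$. By non-degeneracy, $c=\frac{d}{dt}\ell(h_t)|_{t=t_0}\neq0$. Take $\phi$ with $\phi(0)=c$. The smooth function
$$
L(t,\lambda)=\ell\big((1-\lambda)h_t+\lambda h^{(t-t_0)\phi}\big),\qquad 0\leq\lambda\leq1,
$$
satisfies $L(t_0,\lambda)=0$ and $\partial_tL(t_0,\lambda)=c$. So it does not vanish for small $t-t_0\neq0$, and $h_t$ is equivalent to $h^{(t-t_0)\phi}$.
\end{proof}

\subsection{Pushing a face to its boundary}

On faces of dimension larger than $p$, the behavior of a diffeomorphism can be confined to a tiny set, where it costs almost nothing.

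\begin{lemma}
\label{Lpush}
Let $\tau$ be a face of dimension $j>p$ of a grid of size $s$, let $U\supset\mathring\tau$ be open in $\R^n$, and let $G$ be a smooth diffeomorphism of $\R^n$. For every $\delta>0$ there is $\Theta\in\Diff(U)$ such that
$$
\int_\tau|D_\tau(G\circ\Theta)|^p\leq Cs\sum_{\sigma}\int_\sigma|D_\sigma G|^p+\delta,
$$
where the sum is over the $(j-1)$-dimensional faces of $\tau$.
\end{lemma}

\begin{proof}
By scaling we may assume that $\tau=[-1,1]^j\times\{0\}$. Let $R(x)=x/\|x\|_\infty$. Since $p<j$, integration along rays gives
$$
\int_\tau|D_\tau(G\circ R)|^p\leq C\sum_\sigma\int_\sigma|D_\sigma G|^p .
$$
For large $l$ take the piecewise linear function that passes through $(0,0)$, $(1/l,1-3/l)$, $(1-2/l,1-2/l)$ and has slope one afterwards. Smoothing its corners we get $\rho_l$ with $\rho_l'>0$, linear near $0$, such that $\rho_l(r)=r$ for $r\geq1-1/l$ and $\rho_l'(r)\leq2/r$ on $(0,1]$. Moreover, $\rho_l\to1$ and $\rho_l'\to0$ locally uniformly on $(0,1)$. Let
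$$
\theta_l(x)=\rho_l(\|x\|_{2l})\frac{x}{\|x\|_{2l}},\qquad x\in\R^j,
$$
where $\|\cdot\|_{2l}$ is the $\ell^{2l}$ norm. This is a smooth diffeomorphism, equal to the identity outside a compact subset of $\mathring\tau$. On $\tau$ we have $\theta_l\to R$ and $D\theta_l\to DR$ a.e., and $|D\theta_l(x)|\leq C/|x|$. By dominated convergence $G\circ\theta_l\to G\circ R$ in $W^{1,p}(\tau)$. Fix a large $l$ and set
$$
\Theta(x,z)=\big((1-\chi(z))x+\chi(z)\theta_l(x),\,z\big),\qquad z\in\R^{n-j},
$$
where $\chi$ is a cut-off function with $\chi(0)=1$ and small support. For each $z$ the first component is a radial map with increasing profile, so $\Theta\in\Diff(U)$.
\end{proof}

\section{Proof of Theorem~\ref{TA}}
\label{S4}

The main step is to replace a smooth map by a diffeomorphism, at a cost proportional to its energy outside the regular cells.

\begin{proposition}
\label{Pmain}
Let $\Omega\subset Q$ be a Lipschitz domain and let $F$ be a smooth self-map of $Q$. Let $K_1,\dots,K_N\subset\Omega$ be regular cells of $F$ with pairwise disjoint images, and let $K=\bigcup_iK_i$. For every $\delta>0$ there is $g\in\Diff(Q)$ and a compact set $K^*\subset K$ such that $|K\setminus K^*|<\delta$, $g=F$ on $K^*$, and
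$$
\int_{\Omega\setminus K^*}|Dg|^p\leq C\int_{\Omega\setminus K}|DF|^p+\delta .
$$
\end{proposition}

The idea is as follows. We first clear the images of the cells of everything else that $F$ sends there. Then we find a diffeomorphism that agrees with $F$ on most of $K$ and is close to the modified map on the $m$-skeleton of a fine grid. We know nothing about it elsewhere, but Lemma~\ref{Lpush} makes this irrelevant.

\begin{proof}
\step{Step 1. Clearing the images of the cells.}
Let $B_i=F(K_i)=\overline B(c_i,r_i)$ and $\Omega_i=(\Omega\setminus K)\cap F^{-1}(B_i)$. For $y\in B(c_i,r_i/2)$, the radial projection $\pi_y:B_i\setminus\{y\}\to\partial B_i$ from $y$ satisfies $|D\pi_y(z)|\leq Cr_i/|z-y|$. Since $p<n$, averaging over $y$ and using Sard's theorem we find a regular value $y_i\in B(c_i,r_i/2)$ of $F$ with
$$
\int_{\Omega_i}\frac{r_i^p\,|DF(x)|^p}{|F(x)-y_i|^p}\,dx\leq C\int_{\Omega_i}|DF|^p .
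$$
Let $u=\pi_{y_i}\circ F$ on $F^{-1}(B_i)\setminus K_i$, and $u=F$ elsewhere. As $F$ is a diffeomorphism near each cell, $u=F$ near $K$. The map $u$ is defined and locally Lipschitz outside the finite set $S=\bigcup_iF^{-1}(y_i)\setminus K$. Near $S$ its derivative is $O(1/\dist(x,S))$, so $Du\in L^p_\loc$. Points outside $K$ are not mapped into the interior of any $B_i$, and
\begin{equation}
\label{uest}
\int_{\Omega\setminus K}|Du|^p\leq C\int_{\Omega\setminus K}|DF|^p .
\end{equation}

By Lemma~\ref{Ldisc} there is $G_0\in\Diff(Q)$ with $G_0=F$ on $K$. Take an open cube $Q'\Subset Q$ that contains $K$, the balls $B_i$, the closures of $\{F\neq\id\}$ and $\{G_0\neq\id\}$, and their images under $F$. Let $B_i'$ be closed balls concentric with $B_i$ and slightly smaller, and set
$$
K'=\bigcup\nolimits_iK_i\cap F^{-1}(B_i'),\qquad
P=K'\cup(\R^n\setminus Q'),\qquad
M=Q'\setminus\bigcup\nolimits_iB_i' .
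$$
Then $u=F=G_0$ near $P$, and both $u$ and $G_0$ map $\R^n\setminus(P\cup S)$ into $M$. The set $M$ is $(n-2)$-connected, hence $m$-connected. Let $I=\int_{\Omega\setminus P}|Du|^p$.

\step{Step 2. The skeleton.}
Consider a grid of small size $s$; below, $o(1)$ refers to $s\to0$. Let $\mathscr C$ be the finite family of its cubes that are not contained in $P$, and let $\mathscr B$ consist of the cubes of $\mathscr C$ that meet $\Omega$. Define
$$
\mathcal E_j(G)=s^{n-j}\sum_\tau\int_\tau|D_\tau G|^p,
$$
where the sum is over all $j$-dimensional faces of the cubes of $\mathscr B$. These cubes lie in the set $U_s$ of points within distance $\sqrt n\,s$ both from $\Omega$ and from $\R^n\setminus P$. Since $\partial\Omega$ and $\partial P$ have measure zero, $\int_{U_s}|Du|^p=I+o(1)$. By Fubini's theorem we can translate the grid so that its $m$-dimensional faces avoid $S$ and $\mathcal E_m(u)\leq CI+o(1)$.

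Let $Y$ be the union of the $m$-dimensional faces of the cubes of $\mathscr C$, and let $Y_0$ be the union of those which meet $P$. For small $s$ we have $u=G_0$ on $Y_0$. Faces of $Y$ that are not contained in $Y_0$ are disjoint from $P\cup S$. Hence Lemma~\ref{Lskel} applies. It gives $G_m\in\Diff(Q)$ with
$$
G_m=G_0\ \text{ on }P\qquad\text{and}\qquad\mathcal E_m(G_m)\leq CI+o(1).
$$

\step{Step 3. Faces of higher dimension.}
Let $P^*$ be the union of the cubes of the grid that are contained in $P$. For $j=m+1,\dots,n$ we construct $G_j\in\Diff(Q)$, equal to $G_0$ on $P^*$, with
\begin{equation}
\label{rec}
\mathcal E_j(G_j)\leq C\mathcal E_{j-1}(G_{j-1})+o(1).
\end{equation}
Let $\tau$ range over the $j$-dimensional faces of the cubes of $\mathscr B$ that are not contained in $P^*$. Choose pairwise disjoint open sets $U_\tau\subset Q\setminus P^*$, each containing $\mathring\tau$ and disjoint from all other $j$-dimensional faces. As $j>p$, we may apply Lemma~\ref{Lpush} to $G_{j-1}$, $\tau$ and $U_\tau$, with errors as small as we like. Let $G_j$ be $G_{j-1}$ precomposed with all the resulting diffeomorphisms. These faces contribute at most $C\mathcal E_{j-1}(G_{j-1})+o(1)$ to $\mathcal E_j(G_j)$.

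On the remaining faces $G_j=G_0$, and they belong to cubes that meet $\partial P$. Their contribution is at most
$$
C\|DG_0\|_\infty^p\,\big|\{x:\dist(x,\partial P)\leq\sqrt n\,s\}\big|=o(1).
$$
This proves \eqref{rec}.

Let $g=G_n$ and $K^*=K'\cap P^*$. Then $g=F$ on $P^*$ and $|K'\setminus K^*|=o(1)$. The cubes of $\mathscr B$ cover $\Omega\setminus P^*$, so by \eqref{rec} and \eqref{uest},
$$
\int_{\Omega\setminus K^*}|Dg|^p\leq\mathcal E_n(g)+\int_{\Omega\setminus K^*}|DF|^p
\leq C\int_{\Omega\setminus K}|DF|^p+C\int_{K\setminus K'}|DF|^p+o(1).
$$
It remains to take the balls $B_i'$ close to $B_i$, and then $s$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TA}]
Assume (b), and take $F$ and $K=\bigcup_iK_i$ from Lemma~\ref{Lcells}. Then
$$
\int_{\Omega\setminus K}|DF|^p\leq C\eps^p+C\int_{\Omega\setminus K}|Df|^p\to0\qquad\text{as }\eps\to0 .
$$
Apply Proposition~\ref{Pmain} with a sufficiently small $\delta$. Since $Dg=DF$ a.e.\ on $K^*$, the norm $\|Dg-DF\|_{L^p(\Omega)}$ tends to zero with $\eps$. The map $g-F$ vanishes on $K^*$, and $|K^*|\geq|\Omega|/2$ for small $\eps$, so the Poincar\'e inequality shows that $\|g-F\|_{L^p(\Omega)}\to0$ as well. This proves (c), and also the last assertion of the theorem, because $g\in\Diff(Q)$.

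Clearly (c) implies (a). Assume (a), and pass to a subsequence $g_j$ such that $g_j\to f$ and $Dg_j\to Df$ a.e. Then $J_f\geq0$ a.e., and by Fatou's lemma
$$
\int_\Omega\phi(f)J_f\leq\liminf_{j\to\infty}\int_\Omega\phi(g_j)J_{g_j}\leq\int_{\R^n}\phi
\qquad\text{for all }0\leq\phi\in C_c(\R^n).
$$
By Federer's change of variables formula \cite{Hajlasz}, there is a set $Z_0$ of measure zero such that for all Borel $\phi\geq0$ the left hand side equals $\int\phi(y)N(y)\,dy$, where $N(y)$ is the number of points of $f^{-1}(y)\setminus Z_0$. Hence $N\leq1$ outside a Borel set $A$ of measure zero. Taking for $\phi$ the characteristic function of $A$, we see that $J_f=0$ a.e.\ on $f^{-1}(A)$. This gives (b).
\end{proof}

\begin{remark}
\label{RLusin}
Suppose that $f$ satisfies (b) and $J_f>0$ a.e. In the general case of Lemma~\ref{Lcells} we can then take $E_0=\varnothing$, so that $F_2=F_1=f$ on $E$. Let $U_1\subset\Omega$ be a neighborhood of $E$ on which $F_1$ is a diffeomorphism, and let $\chi\in C_c^\infty(U_1)$ equal $1$ on $E$. If $F$ is $C^1$-close enough to $F_1$, the map $\Psi=(F_1|_{U_1})^{-1}\circ(F_1+\chi(F-F_1))$, extended by the identity, is a diffeomorphism of $\Omega$ that is $C^1$-close to the identity, and $F=F_1\circ\Psi$ on $E$. Hence the $C^1$-diffeomorphism $g\circ\Psi^{-1}$ is close to $f$ in $W^{1,p}$ and equals $f$ on $E\cap\Psi(E\cap K^*)$. The complement of this set in $\Omega$ has arbitrarily small measure.
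\end{remark}

\section{Preliminaries for Theorems~\ref{TB} and~\ref{TC}}
\label{S5}

\subsection{Results from differential topology}

We need the exotic sphere of dimension eight.

\begin{lemma}
\label{Lsigma}
There is a closed smooth $8$-manifold $\Sigma$ such that
\begin{enumerate}[(a)]
\item there is a homeomorphism $h:\Sigma\to\Sph^8$ that is a smooth diffeomorphism outside one point $x_*$;
\item $\Sigma$ is not the boundary of a compact stably parallelizable manifold;
\item $\Sigma\times\R^4$ embeds smoothly into $\R^{12}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal G_4$ be the space of maps $\Sph^3\to\Sph^3$ of degree one, and let $\Theta_f^{12,8}$ be the group of framed homotopy $8$-spheres in $\Sph^{12}$. Levine \cite{Levine} constructed an exact sequence
$$
\Theta_f^{12,8}\longrightarrow\pi_8(\mathcal G_4)\longrightarrow P_8\cong\Z ,
$$
in which the first map, followed by stabilization to the stable stem $\pi_8^s$, is the Pontryagin--Thom invariant. The middle group is finite, so the first map is onto. Toda's element $\eps_3\in\pi_{11}(\Sph^3)$ defines a class in $\pi_8(\mathcal G_4)$, and its stabilization does not lie in the image $\{0,\eta\sigma\}$ of the $J$-homomorphism \cite{Toda}. A framed homotopy sphere $\Sigma\subset\Sph^{12}$ that realizes this class satisfies (c), and it satisfies (b) by \cite[Section~4]{KM}. By Smale's theorem \cite{Smale}, $\Sigma$ is the union of two discs glued along the boundary, which gives (a).
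\end{proof}

If one replaces (c) by Whitney's embedding theorem and the stable parallelizability of homotopy spheres \cite{KM}, the proof of Theorem~\ref{TB} below works for $n\geq17$.

Next, we recall the Kirby--Siebenmann class. It measures the difference between the standard piecewise linear structure of an open set and the one pulled back by a homeomorphism.

\begin{lemma}
\label{LKS}
Let $n\geq5$. To each homeomorphism $F:W\to\R^n$ of an open set $W\subset\R^n$ one can assign a class $\Delta(F)\in H^3(W;\Z/2)$ with the following properties.
\begin{enumerate}[(a)]
\item $\Delta$ is compatible with restriction to open subsets, and $\Delta(F\times\id_\R)$ is the pull-back of $\Delta(F)$ to $W\times\R$.
\item If $F$ is a diffeomorphism or is piecewise affine, then $\Delta(F)=0$.
\item If $\Delta(F)=0$, then $F$ is a uniform limit of piecewise affine homeomorphisms. If in addition $n=5$, it is a uniform limit of smooth diffeomorphisms.
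\item If homeomorphisms $F_j$ converge to $F$ locally uniformly and $W'\Subset W$ is open, then $\Delta(F_j)=\Delta(F)$ on $W'$ for large $j$.
\end{enumerate}
Moreover, every $F$ is a uniform limit of locally bi-Lipschitz homeomorphisms.
\end{lemma}

Properties (a)--(c) follow from the product structure theorem, the theorem that concordance implies small isotopy, and the classification of structures \cite[Essays~I, IV and~V]{KS}. The case $n=5$ of (c) uses the fact that $PL/O$ is $6$-connected. Property (d) holds because an embedding close to the inclusion is isotopic to it on a smaller set \cite{EK}. The last statement is due to Sullivan \cite{Sullivan}; see also \cite{TV}.

\subsection{Convergence on submanifolds}

\begin{lemma}
\label{Lconv}
Let $g_j:\Omega\to\R^n$ be locally Lipschitz maps that are bounded in $W^{1,p}_\loc$ and converge in $L^1_\loc$ to a continuous map $f$. Let $Z_1,\dots,Z_r\subset\Omega$ be closed smooth manifolds of dimension less than $p$. Then there are arbitrarily small $v\in\R^n$ such that a subsequence of $g_j$ converges to $f$ uniformly on $\bigcup_i(Z_i+v)$.
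\end{lemma}

\begin{proof}
Pass to a subsequence for which the $L^1$ norms of $g_j-f$ on a neighborhood of $\bigcup_iZ_i$ are summable. By Fubini's theorem and Fatou's lemma, for almost every small $v$ we have $g_j\to f$ in $L^1(Z_i+v)$ for all $i$, and
$$
\liminf_{j\to\infty}\sum\nolimits_i\|g_j\|_{W^{1,p}(Z_i+v)}^p<\infty .
$$
The embedding of $W^{1,p}(Z_i+v)$ into continuous functions is compact, and the lemma follows.
\end{proof}

\subsection{A linking number that acts as a disc}

If a loop bounds a disc, every cohomology class vanishes on it. The next lemma draws the same conclusion from linking numbers of manifolds of about half the dimension.

\begin{lemma}
\label{Llink}
Let $a+b=n-1$, where $a,b\geq2$. Let $V\subset\Sph^n$ be a closed connected smooth hypersurface, and let $W_+$ and $W_-$ be the closures of the components of its complement. Let $B$ be a smooth $a$-sphere in the interior of $W_+$, and let $\alpha:\Sph^1\times\Sph^b\to W_+\setminus B$ be continuous. Assume that $B$ has linking number zero with every $b$-cycle in $V$ and non-zero with $\alpha(\{\mathrm{pt}\}\times\Sph^b)$, and that $H_*(V)$ is torsion-free. Then every class in $H^1(W_+)$ vanishes on the loop $\alpha(\Sph^1\times\{\mathrm{pt}\})$.
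\end{lemma}

\begin{proof}
By Alexander duality, $H^{b+1}(\Sph^n\setminus B)=0$ and $H^b(\Sph^n\setminus B)$ is generated by a class $\omega$ whose value on a cycle is its linking number with $B$. Our assumptions give $\omega|_V=0$. Let $t\in H^1(W_+)$. The class $t\smile\omega\in H^{b+1}(W_+\setminus B)$ vanishes on $V$. By the Mayer--Vietoris sequence of $\Sph^n\setminus B=(W_+\setminus B)\cup W_-$, it is the restriction of a class in $H^{b+1}(\Sph^n\setminus B)$, so it is zero. Therefore
$$
0=\langle\alpha^*(t\smile\omega),[\Sph^1\times\Sph^b]\rangle
=\pm\langle\alpha^*t,[\Sph^1]\rangle\,\langle\alpha^*\omega,[\Sph^b]\rangle ,
$$
and the last factor is not zero.
\end{proof}

\section{Proof of Theorem~\ref{TB}}
\label{S6}

\subsection{General outline of the construction}
Let
$$
c=n-9\geq3,\qquad a=[n/2],\qquad b=n-1-a\leq a ,
$$
let $T$ be the $c$-dimensional torus, and let $V=\Sigma\times T$. We realize $V$ as a smooth hypersurface in $\R^n$ and map it homeomorphically onto the boundary of a solid torus $\overline B{}^9\times T$. The circles of $T$ bound discs outside this solid torus. No smooth embedding of $V$ has this property, since it would force $\Sigma$ to bound a framed manifold. For the same reason we cannot add such discs to the domain. We add instead the configurations from Lemma~\ref{Llink}. They can be placed next to $V$ with $B$ unlinked, while their images are linked.

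\subsection{Construction of the domain and the map}

The product $T\times\R$ embeds smoothly into $\R^{c+1}$. By Lemma~\ref{Lsigma}(c) we can thus regard $V\times\R$ as an open subset of $\R^n$, and we identify $V$ with $V\times\{0\}$. There is also a smooth embedding $E:\R^9\times T\to\R^n$. Define a homeomorphism $F:V\times\R\to\R^n$ by
$$
F(x,\theta,r)=E(e^rh(x),\theta).
$$
It is a smooth diffeomorphism outside the submanifold $Z=\{x_*\}\times T\times\R$ of codimension eight.

Let $X=\R^n\setminus E(B^9(0,1)\times T)$, so that $\partial X=F(V)$. This manifold is simply connected, being a deformation retract of the complement of $E(\{0\}\times T)$, which has codimension nine. Choose disjoint smooth circles $\gamma_1,\dots,\gamma_c\subset V\setminus Z$ that generate $H_1(V)$. By general position, the curves $F(\gamma_i)$ bound disjoint smooth discs in $X$ that meet $\partial X$ transversally, and only along their boundaries.

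We use coordinates $(w,z)\in\R^2\times\R^{n-2}$ and write $\R^{n-2}=\R^{b+1}\times\R^{a-2}$. Let $\Sph^b$ be the unit sphere of $\R^{b+1}$ and fix $\mathbf e\in\Sph^b$. Thickening the discs we get smooth embeddings
$$
H_i:\{|w|\leq1\}\times\R^{n-2}\to X
$$
with disjoint images, such that $H_i^{-1}(\partial X)=\{|w|=1\}\times\R^{n-2}$ and $H_i$ maps $\{|w|=1\}\times\{-\mathbf e\}$ onto $F(\gamma_i)$. After reparametrizing the discs radially and making the thickenings thin, we may assume that
\begin{equation}
\label{collar}
H_i\big(\{1/8\leq|w|\leq1\}\times\R^{n-2}\big)\subset F\big((V\times\R)\setminus Z\big).
\end{equation}

In these coordinates consider the sets
$$
A=\{|w|=1/4\}\times\Sph^b,\qquad
S=\{w_0\}\times\Sph^b,\qquad
R=\{1/4\leq|w|\leq1\}\times\{-\mathbf e\},
$$
where $|w_0|=1/4$. Let $B$ be the $a$-sphere with center $(0,\mathbf e)$ and radius $1/2$ in the subspace $\R^2\times\R\mathbf e\times\R^{a-2}$. It is disjoint from $A\cup R$. The ball that it bounds in this subspace lies in $\{|w|\leq1/2\}$ and meets $S$ only at $(w_0,\mathbf e)$, transversally. Finally, take $y=(2w_0,-\mathbf e)\in R$ and let $I$ be the shortest segment from $y$ to $B$. It meets $A\cup R$ only at $y$, and $(I\cup B)\setminus\{y\}$ is disjoint from the plane $\{z=-\mathbf e\}$.

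Let $\Lambda$ be a smooth radial embedding of $\R^n$ into the ball $B(y,1/8)$, centered at $y$ and equal to the identity near $y$. It preserves the plane $\{z=-\mathbf e\}$ and its complement, and the part of $A\cup R$ in that ball lies in this plane. Hence $\Lambda(I\cup B)$ meets $A\cup R$ only at $y$. In a neighborhood of the compact connected set
$$
\Gamma'=F(V)\cup\bigcup\nolimits_iH_i(A\cup R\cup I\cup B)
$$
define
$$
\psi=
\begin{cases}
F^{-1}&\text{near }F(V)\cup\bigcup_iH_i(A\cup R),\\
F^{-1}\circ H_i\circ\Lambda\circ H_i^{-1}&\text{near }H_i(I\cup B).
\end{cases}
$$
Both formulas make sense by \eqref{collar}, and they agree near the common points $H_i(y)$. The map $\psi$ is a local homeomorphism that is one-to-one on $\Gamma'$, so it is a homeomorphism in a neighborhood of $\Gamma'$. Let $f_0=\psi^{-1}$. It is defined on a connected open neighborhood $W\subset V\times\R$ of $\Gamma=\psi(\Gamma')$, and for small $W$ it is a smooth diffeomorphism on $W\setminus Z$. Note that $\Gamma\setminus V\subset V\times(0,\infty)$. We let $\Omega$ be any smooth domain with $\Gamma\subset\Omega\Subset W$.

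Denote by $A_i,S_i,R_i,I_i,B_i$ the images of $A,S,R,I,B$ under $\psi\circ H_i$. The homology of $V$ is torsion-free. The group $H_b(V)$ has a (possibly empty) basis of smooth submanifolds $\beta_l$, namely products of subtori with a point or with $\Sigma$. By the properties of the ball bounded by $B$, the map $g=f_0$ satisfies
\begin{equation}
\label{links}
\lk\big(g(B_i),g(S_i)\big)=\pm1,\qquad\lk\big(g(B_i),g(\beta_l)\big)=0\qquad\text{for all }i,l .
\end{equation}

The class $\Delta(f_0)$ vanishes on $W\setminus Z$. Since $Z$ has codimension eight, the restriction $H^3(W;\Z/2)\to H^3(W\setminus Z;\Z/2)$ is injective, so $\Delta(f_0)=0$. By Lemma~\ref{LKS}(c) there is a piecewise affine homeomorphism $f:W\to\R^n$ so close to $f_0$ that it satisfies \eqref{links} too. Composing with a reflection if necessary, we get $J_f>0$. This is the map in Theorem~\ref{TB}.

\subsection{No diffeomorphism has these linking numbers}

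\begin{proposition}
\label{Pobs}
No diffeomorphism $g:\Omega\to\R^n$ satisfies \eqref{links}.
\end{proposition}

\begin{proof}
Suppose that $g$ does. After mollification we may assume that $g$ is a smooth diffeomorphism in a neighborhood of $\Gamma$. The hypersurface $g(V)$ divides $\Sph^n$ into two compact manifolds $W_+$ and $W_-$, where $W_+$ contains $g(V\times(0,\delta))$ for small $\delta$. The set
$$
g\big((A_i\cup R_i\cup I_i\cup B_i)\setminus\gamma_i\big)
$$
is connected, is disjoint from $g(V)$, and meets $g(V\times(0,\delta))$. So it lies in the interior of $W_+$.

By \eqref{links}, Lemma~\ref{Llink} applies to $g(V)$, $g(B_i)$ and $g(A_i)$. Thus every class in $H^1(W_+)$ vanishes on the circle factor of $g(A_i)$. The annulus $g(R_i)$ joins this circle to $g(\gamma_i)$ in $W_+$. As the $\gamma_i$ generate $H_1(V)$, the restriction $H^1(W_+)\to H^1(g(V))$ is zero. The Mayer--Vietoris sequence
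$$
H^1(W_+)\oplus H^1(W_-)\longrightarrow H^1(g(V))\longrightarrow H^2(\Sph^n)=0
$$
now shows that $H^1(W_-)\to H^1(g(V))$ is onto. Maps into $T$ are classified by $c$-tuples of classes in $H^1$, so the projection $g(V)\cong\Sigma\times T\to T$ extends to a smooth map $W_-\to T$.

The preimage of a regular value is a compact $9$-manifold with boundary diffeomorphic to $\Sigma$. Its normal bundle in $\Sph^n$ is trivial, so it is stably parallelizable. This contradicts Lemma~\ref{Lsigma}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TB}]
Let $p>[n/2]$, and suppose that diffeomorphisms $g_j$ are bounded in $W^{1,p}_\loc(\Omega)$ and converge to $f$ in $L^1_\loc$. The manifolds $B_i$, $S_i$, $\beta_l$ have dimension at most $[n/2]<p$. By Lemma~\ref{Lconv}, a subsequence converges uniformly on their translates by some $v$ with $|v|<\dist(\Gamma,\partial\Omega)$. For a large $j$, the images of these translates under $g_j$ and under $f$ therefore have the same linking numbers. Both maps are homeomorphisms, so these numbers do not change when $v$ is replaced by $tv$, $0\leq t\leq1$. Hence $g_j$ satisfies \eqref{links}, contrary to Proposition~\ref{Pobs}.
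\end{proof}

\section{Proof of Theorem~\ref{TC}}
\label{S7}

Let $\Pi=\{z\in\mathbb C^3:|z|=1,\ z_1^2+z_2^3+z_3^5=0\}$ be the Poincar\'e homology sphere. Its normal bundle in $\Sph^5$ is trivial, so we can regard $\Pi\times\R^2$ as an open subset of $\R^5$. It bounds a parallelizable $4$-manifold of signature $-8$ \cite{KSch}. By Rokhlin's theorem, every compact smooth spin $4$-manifold with boundary $\Pi$ has signature $8$ modulo $16$.

By the double suspension theorem \cite{Cannon}, the join $\Sph^1*\Pi$ is homeomorphic to $\Sph^5$. Removing the circle $\Sph^1$, which we place through $\infty$, we get a homeomorphism $F:\Pi\times\R^2\to\R^5$ such that each of the sets
$$
X_r(F)=\Sph^5\setminus F(\Pi\times B(0,r))
$$
deformation retracts onto that circle.

\step{Step 1. $\Delta(F)\neq0$.}
Otherwise, by Lemma~\ref{LKS}(c), there is a smooth diffeomorphism $g$ so close to $F$ that $X_3(g)\subset X_2(F)\subset X_1(g)$; the first inclusion follows from degree theory. The inclusion of $X_3(g)$ into $X=X_1(g)$ is a homotopy equivalence, so $X$ is homotopy dominated by a circle. The Mayer--Vietoris sequence gives $H^1(X)\cong H^1(\partial X)\cong\Z$. Hence the projection $\partial X\cong\Pi\times\Sph^1\to\Sph^1$ extends to a smooth homotopy equivalence $X\to\Sph^1$.

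The preimage $N$ of a regular value is a compact stably parallelizable $4$-manifold with boundary $\Pi$. A lift of $N$ divides the contractible universal cover of $X$ into two parts $X_+$ and $X_-$. With rational coefficients, $H_2(N)\to H_2(X_+)\oplus H_2(X_-)$ is an isomorphism. So $H_2(N)$ is the direct sum of the kernels of the two maps $H_2(N)\to H_2(X_\pm)$. The intersection form vanishes on each kernel, because two cycles in $N\subset\partial X_\pm$ that bound in $X_\pm$ have intersection number zero. Thus $N$ has signature zero, a contradiction.

\step{Step 2. The bi-Lipschitz map.}
Let $W_r=\Pi\times B^{n-3}(0,r)\subset\Pi\times\R^{n-3}\subset\R^n$. These inclusions into $\Pi\times\R^{n-3}$ are homotopy equivalences, so by Lemma~\ref{LKS}(a) the class $\Delta(F\times\id_{\R^{n-5}})$ is non-zero on $W_1$. By Sullivan's theorem and Lemma~\ref{LKS}(d), there is a locally bi-Lipschitz homeomorphism $f:\Pi\times\R^{n-3}\to\R^n$ with $\Delta(f)\neq0$ on $W_1$. Let $\Omega=W_2$. Then $f$ is bi-Lipschitz on $\overline\Omega$. By Lemma~\ref{LKS}(b) and (d), it is not a locally uniform limit in $\Omega$ of diffeomorphisms or of piecewise affine homeomorphisms.

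\step{Step 3. Sobolev convergence.}
Let $p>n-1$, and let locally Lipschitz homeomorphisms $g_j$ be bounded in $W^{1,p}_\loc(\Omega)$ and converge to $f$ in $L^1_\loc$. Given a compact set $K\subset\Omega$ and $\eps>0$, cover $K$ by finitely many open balls $B_i\Subset\Omega$ such that the oscillation of $f$ on $\overline{B_i}$ is less than $\eps$. By Lemma~\ref{Lconv}, after a small translation of the balls, a subsequence converges uniformly on $\bigcup_i\partial B_i$. As $g_j$ is an open map, $g_j(B_i)$ lies in the convex hull of $g_j(\partial B_i)$. Therefore $\sup_K|g_j-f|<2\eps$ for infinitely many $j$. It follows that a subsequence converges to $f$ locally uniformly, and Step~2 completes the proof.
\qed

\end{document}
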